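\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.25in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\X}{\mathcal X}
\newcommand{\CC}{\mathcal C}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\NL}{\mathsf{NL}}
\newcommand{\HH}{\mathsf H}
\newcommand{\dq}{\mathsf d}
\newcommand{\Mod}{\mathrm{Mod}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title[A converse theorem for cycle-valued modular forms]{Covers of elliptic curves and a converse theorem for cycle-valued modular forms}
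\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Counting curves in an elliptic target produces modular forms. Milanov, Ruan and Shen \cite{MRS} showed that this happens before any integral is taken: the Gromov--Witten cycles of three elliptic orbifold lines are the coefficients of quasi-modular forms with values in $H^*(\Mb_{g,n})$. Oberdieck and Pixton \cite{OP} proved the same for an elliptic curve. For these fixed targets the cycles are tautological \cite{Te,Ja}. If the elliptic curve is allowed to vary, one obtains the $d$-elliptic loci, which are the basic examples of algebraic cycles that can fail to be tautological.

A modularity theorem says that infinitely many cycles satisfy the linear relations among Fourier coefficients. It does not say which modular forms occur, or even that the cycles are non-zero. The purpose of this paper is to prove the converse for the $d$-elliptic loci on $\M_g$ and on $\A_g$, in every genus.

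Let $\Mod_k$ be the space of modular forms of weight $k$ for $\SL_2(\Z)$, let $a_d(f)$ be the coefficient of $q^d$ in $f$, and let $\Delta=\sum\tau(n)q^n$ be the discriminant. Let $Z_{g,d}$ be the stack of homomorphisms $\ell:E\to A$ from an elliptic curve to a principally polarized abelian $g$-fold, such that the polarization has degree $d\geq1$ on $E$. It defines a class $\NL_{g,d}\in H^{2g-2}(\A_g)$. Put
\[
\NL_{g,0}=\frac{(-1)^g}{24}\lambda_{g-1},\qquad \Theta_g=\sum_{d\geq0}\NL_{g,d}\,q^d .
\]
The Torelli pullback $\HH_{g,d}\in H^{2g-2}(\M_g)$ of $\NL_{g,d}$ is the class of the Hurwitz space of degree $d$ covers of a variable elliptic curve. The following theorem, conjectured in \cite{GL,IL}, is due to Garc\'ia, Greer and Iribar L\'opez; see also \cite{Y}.

\begin{theorem}[\cite{GGI}]\label{ggi}
For $g\geq 2$ we have $\Theta_g\in H^{2g-2}(\A_g)\otimes\Mod_{2g}$.
\end{theorem}

Tautological classes of codimension $g-1$ vanish on $\M_g$ by Looijenga's theorem \cite{Lo}, so $\HH_{g,0}=0$. Clearly $\HH_{g,1}=0$. Thus only forms divisible by $\Delta^2$ can occur on $\M_g$. Our main result is that all of them do.

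\begin{theorem}\label{main}
Let $g\geq2$. A finite sum $\sum_d c_d\HH_{g,d}$ vanishes in $H^{2g-2}(\M_g)$ if and only if $\sum_d c_d\,a_d(f)=0$ for every $f\in\Delta^2\,\Mod_{2g-24}$.
\end{theorem}

\begin{corollary}\label{cor}
Put $r=\dim\Mod_{2g-24}$.
\begin{enumerate}
\item The classes $\HH_{g,2},\dots,\HH_{g,r+1}$ are a basis of the span of all $\HH_{g,d}$. No non-zero class in this span is tautological.
\item The bielliptic class $\HH_{g,2}$ is non-tautological if and only if $g=12$ or $g\geq14$.
\item $\HH_{g,d}=0$ if and only if the Hecke operator $T_d$ acts by a scalar on the cusp forms of weight $2g$.
\end{enumerate}
\end{corollary}

We also obtain the converse on $\A_g$, which is Conjecture 2 of \cite{GGI}.

\begin{theorem}\label{mainA}
Let $g\geq2$. A finite sum $\sum_{d\geq0} c_d\NL_{g,d}$ vanishes in $H^{2g-2}(\A_g)$ if and only if $\sum_d c_d\,a_d(f)=0$ for every $f\in\Mod_{2g}$.
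\end{theorem}

As explained in \cite{GGI}, this and a bound of Ta\"ibi imply that the pure part of $H^{2g-2}(\A_g)$ is spanned by tautological classes and the $\NL_{g,d}$.

Let us compare with earlier work. Graber and Pandharipande \cite{GP} introduced the idea of detecting a bielliptic cycle on the boundary by the cohomology class of $\Delta$. Van Zelm \cite{vZ} proved $\HH_{12,2}\neq0$, and Lian \cite{Li} related the closures of the $d$-elliptic loci to $a_d(\Delta^2)$. Loci of double covers give non-tautological algebraic classes on $\M_g$ for $g\geq16$ \cite{A+}; these are bielliptic when $g$ is even. To our knowledge, no non-tautological algebraic class was known on $\M_{14}$ or $\M_{15}$. In \cite{GGI}, Theorem \ref{main} is proved for $g\leq13$. Theorem \ref{mainA} is proved there for $g\leq7$, for $g=12$, and for even $16\leq g\leq6000$, using the numerical verification of Maeda's conjecture. Our results are unconditional. They concern cohomology and elliptic targets, and we do not address modularity for general Calabi--Yau manifolds.

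The proof has two parts. First we degenerate to an elliptic curve and a curve of genus two meeting at eleven points. The generating series becomes $\Delta$ times a series of classes in $H^3$ of a local system on $\A_2$. In the spirit of Hirzebruch and Zagier \cite{HZ}, we intersect these classes with each other. Every eigenform appears, because a Rankin--Selberg $L$-function does not vanish at $s=1$. This accounts for the forms divisible by $\Delta^3$. It then remains to show that $\HH_{g,2}\neq0$. In even genus this follows from another degeneration. In odd genus we use a geometric realization of the Serre derivative, which relates genus $g+1$ to genus $g$. The choice of degenerations is guided by the work of Petersen and Tommasi on local systems on $\A_2$ \cite{Pe,PT}, although we do not use their results.

In Section \ref{s2} we study the cycles $\NL_{g,d}$ near the boundary and construct the Serre derivative. Section \ref{s3} contains the independence theorem on $\A_2$, and Section \ref{s4} transfers it to $\M_g$. In Section \ref{s5} we treat odd genus and finish the proofs.

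Throughout, moduli spaces are stacks and cohomology has complex coefficients. A class on a smooth stack is \emph{pure} if it extends to a smooth compactification. We use the following consequence of \cite[8.2.8]{De}: a pure class which vanishes outside a union of smooth divisors is a sum of Gysin images of pure classes on those divisors.

\section{Noether--Lefschetz cycles near the boundary}\label{s2}

\subsection{The product formula}\label{prod}
Let $V$ be the local system $H_1(A,\C)$ with its symplectic form $\omega$, which we use to identify $V$ with its dual. We write $\EE$ for the Hodge bundle and $\ell^\dagger:A\to E$ for the dual of $\ell$. If $e_1,e_2$ is an oriented basis of $H_1(E,\Z)$, we put
\[
\theta_\ell=\ell(e_1)\wedge\ell(e_2)\in\Lambda^2V .
\]

The stack $Z_{h,d}$ is smooth, and it is finite and unramified over $\A_h$. Locally on $\A_1\times\A_h$, a given non-zero map of lattices is holomorphic along the transverse zero locus of a section of $\EE_E^\vee\otimes\EE_A^\vee$ (see \cite[\S2]{GGI}). For a product $A=E_1\times B$ this section splits according to $\ell=(\ell_1,\ell_2)$. Hence the pullback of $Z_{h,d}$ to $\A_1\times\A_{h-1}$ is a disjoint union indexed by the degrees $n_1+n_2=d$ of $\ell_1,\ell_2$.
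\begin{itemize}
\item If $n_1,n_2>0$, the piece is $Z_{1,n_1}\times_{\A_1}Z_{h-1,n_2}$, fibered over the source $E$. It is smooth of the expected dimension and counts with multiplicity one.
\item If $n_i=0$, the $i$-th summand of the section vanishes identically, and the piece is weighted by the Euler class of that summand.
\end{itemize}
We call this the \emph{product formula}. It applies equally to cycles carrying a class with local coefficients.

The stack $Z_{1,n}$ is the Hecke correspondence $T_n$, \'etale of degree $\sigma_1(n)$ over $\A_1$. Let $\alpha,\bar\alpha\in H^1_c(\A_1,\Sym^{10}V)$ be the holomorphic and anti-holomorphic Eichler--Shimura eigenclasses of $\Delta$. Then $T_n$ acts on both by $\tau(n)$, and their intersection number $(\alpha,\bar\alpha)$ is non-zero.

\subsection{Degenerating abelian varieties}
Let $g=h+a$, let $I\subset\Z^{2g}$ be a primitive isotropic sublattice of rank $a$, and let $\mathcal N\to\A_g$ be the covering attached to the subgroup of $\Sp_{2g}(\Z)$ fixing $I$ pointwise. For $A\in\mathcal N$, the group $G=\mathrm{Lie}(A)/I^\perp$ is an extension of some $B\in\A_h$ by $(\C^*)^a$, classified by points $u_1,\dots,u_a\in B$. This defines a map from $\mathcal N$ to the fiber power $\X_h^a$ of the universal abelian variety. Let $Z^a_{h,d}$ be the cycle on $\X_h^a$ given by
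\[
\{(\ell:E\to B,\ u_1,\dots,u_a)\ :\ \deg\ell=d,\ \ell^\dagger(u_i)=0\text{ for all }i\}.
\]

The space $\mathcal N$ is the product of a compact torus bundle over $\X_h^a$ and the cone of positive definite $a\times a$ matrices $Y$. When $a=1$, it is a punctured disc bundle. Filling in the punctures gives Mumford's partial compactification $\A_g'=\A_g\cup D$ \cite{Mu}. The divisor $D$ is smooth, and $\iota:\X_{g-1}\to D$ is \'etale of degree two.

\begin{lemma}\label{deg}
\begin{enumerate}
\item If $a\geq2$, then $\NL_{g,d}$ and $[Z^a_{h,d}]$ have the same pullback to $\mathcal N$.
\item If $a=1$, then near $D$ the stack $Z_{g,d}$ consists of the preimage of $Z^1_{h,d}$, together with branches on which $E$ degenerates. The latter lie over torsion multisections of $\X_h$.
\end{enumerate}
\end{lemma}

\begin{proof}
The homomorphisms with $\ell(H_1(E,\Z))\subset I^\perp$ form an open and closed part of the pullback of $Z_{g,d}$. They are the homomorphisms $E\to G$, that is, the homomorphisms $E\to B$ along which the extension splits. So this part is the preimage of $Z^a_{h,d}$.

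Consider any other $\ell$, at a point with cone coordinate $tY$ lying over a fixed compact subset of $\X_h^a$. Filter $H_1(A,\mathbb R)$ by giving $I$, $I^\perp/I$ and $I^\vee$ the weights $-1,0,1$, and split the filtration orthogonally for the Hodge metric. On the weight $j$ part of $\Lambda^2H_1$ the norm is comparable to $t^{j/2}$ times a fixed norm. The bivector $\theta_\ell$ is invariant under the complex structure and has norm $d$. Its highest non-zero component is integral. For $t\gg0$ its components of weights $2$ and $1$ therefore vanish. This means that $\theta_\ell=x\wedge y$ with $0\neq y\in I$ and with $x$ having non-zero image $\bar x\in I^\vee$.

The complex structure exchanges $I^\vee$ and $I$ by means of $tY$. Hence $Y\bar x$ is proportional to $y$. If $a\geq2$, this is impossible when the entries $Y_{ij}$, $i\leq j$, are linearly independent over $\Q$. Every compact cycle in $\mathcal N$ can be moved to such a level $tY$, and (1) follows.

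If $a=1$, the length of $y$ tends to zero, so $E$ degenerates. Moreover, the orthogonal complement of $\ell(H_1(E))$ is a rational complex subspace of $I^\perp_{\mathbb R}$. It splits $G$ up to isogeny, so $u_1$ is torsion.
\end{proof}

\subsection{The Serre derivative}
Put $\dq=q\,d/dq$ and $G_2=-\frac1{24}+\sum\sigma_1(n)q^n$. The Serre derivative $\vartheta:\Mod_{2g}\to\Mod_{2g+2}$ is $\vartheta=\dq+4gG_2$.

Let $\overline{\NL}_{g+1,d}$ be the class of the closure of our cycle in $\A'_{g+1}$, where $g\geq2$ and $d\geq1$. The product map extends to $\overline\A_1\times\A_g\to\A'_{g+1}$. Near $D$ its image is the preimage of the zero section $e$ of $\pi:\X_g\to\A_g$. Its normal bundle is $\EE_1^\vee\boxtimes\EE_g^\vee$, also at the cusp, where $u_1$ is a normal coordinate.

By Lemma \ref{deg}(2), any branch of the closure which meets $\overline\A_1\times\A_g$ at the cusp has $\ell_1=0$ or $\ell_2=0$. So the product formula applies. Since $\deg\EE_1=\frac1{24}$, it gives
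\begin{equation}\label{r1}
\int_{\overline\A_1}\overline{\NL}_{g+1,d}
=-\frac1{24}\NL_{g,d}+\sum_{n=1}^{d}\sigma_1(n)\,\NL_{g,d-n}=a_d(G_2\Theta_g).
\end{equation}
A torsion multisection is homologous to a multiple of $e$. Hence
\begin{equation}\label{r2}
\iota^*\overline{\NL}_{g+1,d}\in[Z^1_{g,d}]+\Q\,[e].
\end{equation}

Let $U_g\subset\Mod_{2g}$ be the space of forms obtained by applying linear functionals to $\Theta_g$.

\begin{proposition}\label{serre}
For $g\geq2$ we have $\vartheta U_g\subset U_{g+1}$.
\end{proposition}

\begin{proof}
Let $\theta\in H^2(\X_g)$ be the symmetric theta class which is trivial along $e$. Recall that $\theta^g=g!\,[e]$, and that $\iota^*D=-2\theta$ \cite{Mu}. For $x\in H^{2g}(\A'_{g+1})$ put
\[
t(x)=\int_{\overline\A_1}x+\frac1{4\,g!}\,\pi_*(\theta^{g-1}\iota^*x)\ \in H^{2g-2}(\A_g).
\]
If $x$ vanishes on $\A_{g+1}$, then $x=\iota_*\beta$ with $\beta$ pulled back from $D$, and $\iota^*x=-4\theta\beta$. The two terms of $t(x)$ are then $e^*\beta$ and $-e^*\beta$. So $t(x)$ depends only on the restriction of $x$ to $\A_{g+1}$.

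The degree of $\theta^{g-1}$ on $\ker\ell^\dagger$ is $(g-1)!\,d$, and $\theta\cdot[e]=0$. By \eqref{r1} and \eqref{r2},
\[
t(\overline{\NL}_{g+1,d})=\frac1{4g}\,a_d(\vartheta\Theta_g),\qquad d\geq1 .
\]
A modular form of positive weight is determined by its coefficients with $d\geq1$. The claim now follows from Theorem \ref{ggi}.
\end{proof}

\section{Humbert cycles and Hecke eigenforms}\label{s3}

\subsection{Harmonic coefficients}\label{harm}
In this section $V$ has rank four. A \emph{trace} in $V^{\otimes n}$ is a sum of tensors which contain the invariant bivector in two of their slots. Let $W_{k,m}$ be the span of the tensors $x^{\otimes k}\otimes(x\wedge y)^{\otimes m}$ in $V^{\otimes (k+2m)}$ modulo traces. By Weyl's construction, this is the irreducible representation of $\Sp(V)$ of highest weight $(k+m,m)$. It carries an invariant non-degenerate pairing. Its dual is the space of polynomials $R(x,y)$ of bidegree $(k+m,m)$ which satisfy $R(x,y+tx)=R(x,y)$ and are harmonic for the quadratic form $\omega(x,y)$ on $V\oplus V$.

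Suppose that $V=V_1\oplus V_2$ is a sum of symplectic planes, and write $\omega(x,y)=n_1+n_2$ accordingly. If $h$ is harmonic of degree $k-2$ on $V_1\oplus V_1$, the normalized Laplacian sends $n_1^ih$ to $i(i+k-1)n_1^{i-1}h$. Let $h_1,h_2$ be non-zero harmonic polynomials of degrees $k-2,l-2$ on the two summands, and let $P$ be homogeneous of degree $m$. It follows that $h_1h_2P(n_1,n_2)$ is harmonic exactly when $P$ is a multiple of the Rankin--Cohen polynomial
\begin{equation}\label{rc}
P^{k,l}_m(n_1,n_2)=\sum_{i=0}^m(-1)^i\binom{m+k-1}{m-i}\binom{m+l-1}{i}n_1^i\,n_2^{m-i}.
\end{equation}

Fix $m\geq0$, and put $W=W_{10,m}$, $P=P_m^{12,2}$ and $\kappa=2m+14$. A homomorphism $\ell:E\to B$ to an abelian surface defines
\[
c_\ell:\Sym^{10}H_1(E)\to W,\qquad v^{10}\mapsto\ell(v)^{\otimes10}\otimes\theta_\ell^{\otimes m}.
\]
Let $Z_d(\alpha)\in H^3(\A_2,W)$ be the Gysin image of the class $c_\ell(\alpha)$ on $Z_{2,d}$.

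The $\Sp(V_2)$-invariant polynomials in $W^\vee$ are polynomials in $x_1,n_1,n_2$. By \eqref{rc} they are the products $h(x_1)P(n_1,n_2)$ with $\deg h=10$. Let $\ell'$ be the inclusion of $V_1$. The map $c_{\ell'}$ is non-zero, since the symplectic similitudes have a dense orbit on $V\oplus V$. Thus $c_{\ell'}$ identifies $\Sym^{10}V_1$ with $W^{\Sp(V_2)}$, and the pairing on $W$ can be normalized so that
\begin{equation}\label{pair}
\langle c_\ell(v^{10}),c_{\ell'}(v'^{10})\rangle=\omega(\ell_1v,v')^{10}\,P(\deg\ell_1,\deg\ell_2).
\end{equation}

The goal of this section is the following theorem.

\begin{theorem}\label{humbert}
Let $\varphi=\sum_{d\geq1}c_d\,a_d$ be a finite sum.
\begin{enumerate}
\item If $\sum c_dZ_d(\alpha)=0$ in $H^3(\A_2,W)$, then $\varphi$ vanishes on all cusp forms of weight $\kappa$.
\item If $\sum c_dZ_d(\alpha)=0$ in $H^3(\M_2,W)$, then $\varphi$ vanishes on $\Delta^2\Mod_{\kappa-24}$.
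\end{enumerate}
\end{theorem}

\subsection{A Rankin--Selberg lemma}

\begin{lemma}\label{rs}
There are constants $C,C'$, and a constant $\gamma_f\neq0$ for each normalized cuspidal eigenform $f$ of weight $\kappa$, such that for all $d\geq1$
\[
\sum_{n=1}^{d-1}P(n,d-n)\,\tau(n)\,\sigma_1(d-n)=\sum_f\gamma_f\,a_d(f)+(Cd^m+C'd^{m+1})\tau(d).
\]
\end{lemma}

\begin{proof}
Write $P=\sum r_in_1^in_2^{m-i}$ and put $F_0=\sum r_i\,\dq^i\Delta\cdot\dq^{m-i}G_2$. The left side differs from $a_d(F_0)$ by a constant times $d^m\tau(d)$.

Let $\mathfrak l$ be the multiple of $\partial/\partial G_2$ for which $[\mathfrak l,\dq]$ is the weight operator on quasi-modular forms. For $F$ of weight $k$ we have $\mathfrak l\,\dq^iF=i(i+k-1)\dq^{i-1}F+\dq^i\mathfrak lF$. Since $\mathfrak lG_2$ is constant, the recursion defining \eqref{rc} shows that $\mathfrak lF_0$ is a multiple of $\dq^m\Delta$. Hence $F=F_0-C'\dq^{m+1}\Delta$ is a cusp form of weight $\kappa$ for a suitable $C'$. We must show that its Petersson product with each $f$ is non-zero.

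The form $F$ is unchanged if we replace $G_2$ by its non-holomorphic completion $\widehat G_2$ and $\dq$ by the Maass--Shimura operator $\widehat\dq$. The image of $\widehat\dq$ is orthogonal to $f$. Integration by parts gives
\[
\langle F,f\rangle=\Big(\sum_i(-1)^ir_i\Big)\,\langle\Delta\cdot\widehat\dq^{\,m}\widehat G_2,\,f\rangle,
\]
and the sum is positive. By \cite[Theorem 2]{Sh}, the last product is a non-zero multiple of the analytic continuation of $\sum a_n(f)\tau(n)n^{-s}$ at $s=m+13$. In the unitary normalization this value is $L(1,f\times\Delta)/\zeta(2)$. Rankin--Selberg $L$-functions do not vanish on the line $\mathrm{Re}\,s=1$ \cite{Sd}.
\end{proof}

\subsection{Intersection numbers}
Let $j:\A_2\to\A_2'$ be the inclusion. Along $D$ the sheaf $j_*W$ is the local system $W^N$ of invariants of the local monodromy. We write $W_N$ for the coinvariants.

Let $Z'_d$ be obtained from $Z_{2,d}$ by adding the boundary points of the branches of the first kind in Lemma \ref{deg}(2). The map $\nu:Z_d'\to\A_2'$ is an immersion transverse to $D$. The map $Z_d'\to\A_1$ recording $E$ is proper, because a degeneration of $B$ in which $E$ stays smooth has toric rank at most one. At the new points $\ell$ takes values in $I^\perp$, so $c_\ell$ extends to a map into $\nu^*j_*W$. We obtain compactly supported Gysin classes
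\[
Z'_d(\alpha),\ Z'_d(\bar\alpha)\in H^3_c(\A_2',j_*W),
\]
and $Z'_d(\alpha)$ restricts to $Z_d(\alpha)$. Let $b(d,n)$ be the intersection number of $Z'_d(\alpha)$ and $Z'_n(\bar\alpha)$.

\begin{lemma}\label{b1}
There is a constant $C''$ such that, with a sign independent of $d$,
\[
b(d,1)=\pm(\alpha,\bar\alpha)\sum_{n=1}^{d-1}P(n,d-n)\,\tau(n)\,\sigma_1(d-n)+C''d^m\t au(d).
\]
\end{lemma}

\begin{proof}
We have $Z_1'=\A_1\times\overline\A_1$. Near $D$, the branches of $Z'_d$ lie over torsion sections of $\X_1$, so each of them either equals $Z'_1$ or misses it. We may therefore apply the product formula, with coefficients given by \eqref{pair}.

On a piece with $n_1,n_2>0$, the factor $Z_{1,n_2}$ contributes $\sigma_1(n_2)$. The factor $Z_{1,n_1}$ contributes $(T_{n_1}\alpha,\bar\alpha)$, and the coefficients contribute $P(n_1,n_2)$. If $\ell_1=0$, then \eqref{pair} vanishes. The piece with $\ell_2=0$ is $Z_{1,d}\times\overline\A_1$, and its class is $d^m\tau(d)Z_1'(\alpha)$. This gives the last term, which is $d^m\tau(d)$ times a constant.
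\end{proof}

The next argument is a version, with coefficients, of the Hecke equivariance in \cite{GGI}.

\begin{lemma}\label{hecke}
If $n$ is squarefree and prime to $d$, then $b(d,n)=b(dn,1)$.
\end{lemma}

\begin{proof}
Let $T(p)$ be the correspondence of isogenies $\phi:B'\to B$ which multiply the polarization by a prime $p$. It acts on coefficients by $\phi_*$. It extends to a finite correspondence of $\A_2'$. Near $D$ this is a covering branched along $D$, lying over an \'etale correspondence of $D$. So it takes closures of our cycles to closures, and we may compute it over $\A_2$. It is self-adjoint, because $\phi\mapsto\phi^\dagger$ exchanges its two projections.

Let $p\nmid d$. Applied to $Z'_d(\alpha)$, the operator $T(p)$ counts a homomorphism $\ell:E\to B$ of degree $pd$ once for each Lagrangian subspace of $H_1(B,\Z/p)$ containing the image of $\ell$. This image is isotropic, and it is non-zero because $p^2\nmid pd$. If it has rank two, there is one such subspace. If it has rank one, there are $p+1$, and $\ell$ factors uniquely through an isogeny $E\to E'$ of degree $p$. Hence
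\[
T(p)Z'_d(\alpha)=Z'_{pd}(\alpha)+p^{m+1}\tau(p)\,Z'_d(\alpha).
\]
The same holds for $\bar\alpha$. Self-adjointness gives $b(pd,n)=b(d,pn)$ whenever $p\nmid dn$, and the lemma follows by induction.
\end{proof}

\begin{lemma}\label{bdry}
Suppose that $x\in H^3(\A_2',j_*W)$ vanishes on $\A_2$. Then the intersection number of $x$ with $Z'_n(\bar\alpha)$ is $n^{m+1}\tau(n)$ times a constant independent of $n$.
\end{lemma}

\begin{proof}
The class $x$ comes from $H^3_D(\A_2',j_*W)=H^1(D,W_N)$. So the intersection number is a linear function of the class $\partial_n\in H_1(D,W^N)$ of the intersection of $Z'_n(\bar\alpha)$ with $D$. We claim that $\partial_n=n^{m+1}\tau(n)\,\partial_1$.

We compute on $\X_1$, which is the classifying space of $\SL_2(\Z)\ltimes\Z^2$. Since $\Z^2$ acts unipotently on $W^N$, the homology is unchanged if we enlarge the group to $\SL_2(\Z)\ltimes\Q^2$. The cycle $\partial_n$ lies on $Z^1_{1,n}$, which is \'etale of degree $n$ over $Z_{1,n}$. At a point of $Z^1_{1,n}$, the map $\ell:H_1(E)\to I^\perp$ lifts an isogeny $\ell_0$ of degree $n$. A unique element of $\Q^2$ carries $\ell$ to the lift of $\ell_0$ belonging to the zero section. It conjugates the fundamental group of this component into $\SL_2(\Z)$, and it carries $c_\ell$ to $n^m\,c_{\ell'}\circ\Sym^{10}\ell_0$. Inner automorphisms act trivially on group homology. So $\partial_n$ is $n\cdot n^m$ times the class $T_n\bar\alpha$ placed on the zero section, as claimed.
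\end{proof}

\begin{proof}[Proof of Theorem \ref{humbert}]
(1) Apply Lemma \ref{bdry} to $x=\sum c_dZ'_d(\alpha)$. Let $n$ be squarefree and prime to every $d$ with $c_d\neq0$. Lemmas \ref{rs}, \ref{b1} and \ref{hecke}, together with multiplicativity, give
\begin{equation}\label{chars}
\sum_f\gamma_f\,\varphi(f)\,a_n(f)=C_1n^m\tau(n)+C_2n^{m+1}\tau(n),
\end{equation}
with $C_1,C_2$ independent of $n$.

Fix $f$, and let $\chi$ be any of the other multiplicative functions in \eqref{chars}. Then $a_p(f)\neq\chi(p)$ for infinitely many primes $p$. For another eigenform, and for $n^{m+1}\tau(n)$, this is strong multiplicity one. For $n^m\tau(n)$, equality would give $a_p(f)=O(p^{(\kappa-3)/2})$, contradicting the pole of $L(s,f\times f)$.

Choose distinct large primes $p_\chi$ with $a_{p_\chi}(f)\neq\chi(p_\chi)$. Apply to \eqref{chars} all the operators $F(n)\mapsto F(p_\chi n)-\chi(p_\chi)F(n)$, and set $n=1$. Only the term of $f$ survives. Hence $\gamma_f\varphi(f)=0$, and so $\varphi(f)=0$.

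(2) The complement of $\M_2$ in $\A_2$ is the smooth divisor $(\A_1\times\A_1)/S_2$. By Section \ref{harm}, its first cohomology with coefficients in $W$ is $H^1(\A_1,\Sym^{10}V)$. Thus $\sum c_dZ_d(\alpha)=Z_1(\alpha')$ for some $\alpha'$ in this group. The maps $Z_d$ are morphisms of mixed Hodge structures, with the same Tate twist. So we may take $\alpha'$ to have the Hodge type of $\alpha$, that is, $\alpha'=c\alpha$. By (1), $\varphi-c\,a_1$ vanishes on all cusp forms. This implies (2).
\end{proof}

\section{Restriction to curves of genus two}\label{s4}

\subsection{Pure classes and local systems}
Let $\M_2^w$ be the finite cover of $\M_2$ given by the choice of a Weierstrass point. Let $M$ be either $\M_2^w$ or $\M_{1,1}\times\M_2^w$. Each universal curve over $M$ has an involution and a fixed section $w$, which in genus one is the origin.

The normal bundle of $w$ is torsion, so $w^2=0$. The involution and the section decompose the cohomology of the curve into three parts, with coefficients $\C\cdot1$, $V$ and $\C\cdot w$. The product is the fiberwise one. Indeed, the product of two odd classes is even and restricts to zero on $w$. In the same way, the diagonal class is $w_1+w_2$ plus the invariant bivector in $V\otimes V$. The relative canonical class is $0$ or $2w$.

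On a fiber product $\mathcal Y$ of copies of these curves we obtain a K\"unneth decomposition, with one \emph{slot} for each point. The \emph{odd part} of a class is its component with $V$ in every slot. The formula for the diagonal gives the following observation.

\begin{lemma}\label{traces}
Suppose that a class on $\mathcal Y$ lies in the ideal generated by the diagonals and the classes $w$. Then each of its components having only $1$ and $V$ in the slots is a sum of traces.\qed
\end{lemma}

We use two families of stable curves of genus $g$.
\begin{itemize}
\item[(I)] Take a curve $C$ of genus two and glue $g-2$ pairs of its points.
\item[(II)] Take an elliptic curve $E_1$ and a curve $C$ of genus two. Glue the origin to $w$, glue ten more points of $E_1$ to ten points of $C$, and glue $m=g-13$ pairs of points of $C$.
\end{itemize}
In each case the base is a configuration space $\mathcal Y^\circ\subset\mathcal Y$. Let $\mathcal F\to\mathcal Y^\circ$ be the torus bundle of smoothing parameters of the nodes. Plumbing defines a continuous map $\xi:\mathcal F\to\M_g$, which is homotopic in $\Mb_g$ to the gluing map.

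If $x\in H^*(\M_g)$ is pure, then $\xi^*x$ is the pullback of a pure class on $\mathcal Y$. Define $\rho(x)$ to be the odd part of this class, modulo traces. To see that it is well defined, note that $\mathcal F$ is the complement of a union of smooth divisors in a vector bundle over $\mathcal Y$. A pure class vanishing on $\mathcal F$ is a sum of Gysin images from these divisors. It therefore lies in the ideal of Lemma \ref{traces}.

Let $B=J(C)$ in case (I), and $B=E_1\times J(C)$ in case (II). Put $h=\dim B$ and $a=g-h$, and assume $a\geq2$. Embed the curves in $B$ using the base point $w$. The extension classes of the generalized Jacobian are the differences $u_i=p_i-p_i'$ of the $a$ pairs of moving points.

\begin{proposition}\label{rho}
Up to a sign independent of $d$, the class $\rho(\HH_{g,d})$ is the pullback to $M$ of the class of $Z_{h,d}$ with coefficient $\theta_\ell^{\otimes a}$. Here the two slots of the $i$-th factor $\theta_\ell$ are projected to the homology of the curves containing $p_i$ and $p'_i$.
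\end{proposition}

\begin{proof}
The monodromy of $\xi$ fixes the vanishing cycles. So the Torelli map on $\mathcal F$ lifts to $\mathcal N$, and the induced map to $\X_h^a$ is homotopic to $(B,u_1,\dots,u_a)$. By Lemma \ref{deg}(1), $\xi^*\HH_{g,d}$ is the pullback of $[Z^a_{h,d}]$. This is the Gysin image from $Z_{h,d}$ of the product of the classes $[\ell^\dagger p_i=\ell^\dagger p'_i]$. Each factor is pulled back from the diagonal of $E\times E$, and involves its own two slots. Its odd part is the stated projection of $\pm\theta_\ell$.
\end{proof}

\subsection{Forms divisible by $\Delta^3$}

\begin{proposition}\label{cube}
Let $g\geq13$. If $\sum c_d\HH_{g,d}=0$, then $\varphi=\sum c_da_d$ vanishes on $\Delta^3\Mod_{2g-36}$.
\end{proposition}

\begin{proof}
We use family (II), and apply the product formula to Proposition \ref{rho}. Write $\theta^{12}$ for the component of $\theta_\ell$ in $H_1(E_1)\otimes H_1(C)$. The coefficient is $(\theta^{12})^{\otimes10}\otimes\theta_{\ell_2}^{\otimes m}$. It vanishes if $\ell_1=0$ or $\ell_2=0$, so only the transverse pieces $Z_{1,n_1}\times_{\A_1}Z_{2,n_2}$ contribute.

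Contracting the coefficient with $v^{10}\in\Sym^{10}H_1(E_1)$ gives $c_{\ell_2}((\ell_1^\dagger v)^{10})$. Multiply $\rho(\HH_{g,d})$ by the class $\alpha$ on $\M_{1,1}$ and integrate over this factor. The factor $Z_{1,n_1}$ acts on $\alpha$ by $\tau(n_1)$, so the result is
\[
\pm\sum_{n=1}^{d-1}\tau(d-n)\,Z_n(\alpha)\ \in H^3(\M_2^w,W).
\]
Pullback from $\M_2$ to $\M_2^w$ is injective. Hence Theorem \ref{humbert}(2) applies to the functional $f\mapsto\varphi(\Delta f)$, in weight $\kappa=2g-12$.
\end{proof}

\subsection{The bielliptic class in even genus}
From now on $\rho$ refers to family (I).

\begin{proposition}\label{even}
If $g\geq12$ is even, then $\rho(\HH_{g,2})\neq0$.
\end{proposition}

\begin{proof}
Let $z\in H^2(\A_2,W_{0,g-2})$ be the class of $Z_{2,2}$ with coefficient $\theta_\ell^{\otimes(g-2)}$. Suppose that $\rho(\HH_{g,2})=0$. By Proposition \ref{rho}, $z$ vanishes on $\M_2$, so it is a Gysin image from the divisor of products. The normal bundle of this divisor is torsion. Hence $z$ restricts to zero on $\A_1\times\A_1$.

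On the other hand, put $k=g-12$. For $v_i\in V_i$ consider the polynomial
\[
\big(\omega(x,v_1)\omega(y,v_2)-\omega(y,v_1)\omega(x,v_2)\big)^{10}\,P^{12,12}_k(n_1,n_2).
\]
The first factor is a sum of products of harmonic polynomials of degree ten on the two summands. So the whole polynomial is harmonic. It defines a map of local systems $W_{0,g-2}\to\Sym^{10}V_1\otimes\Sym^{10}V_2$.

We compute the image of $z$ by the product formula. The coefficient vanishes unless $n_1=n_2=1$. That piece is the diagonal of $\A_1\times\A_1$. Therefore the image of $z$ pairs with $\alpha\boxtimes\bar\alpha$ to give $\pm(\alpha,\bar\alpha)P_k^{12,12}(1,1)$. By \eqref{rc}, $P_k^{12,12}(1,1)$ is the coefficient of $t^k$ in $(1-t^2)^{k+11}$. It is non-zero because $k$ is even. This is a contradiction.
\end{proof}

\section{Odd genus and the converse theorems}\label{s5}

The last argument fails in odd genus, so we imitate Proposition \ref{serre}. The Torelli image of the boundary is much smaller than $\X_g$, and the boundary terms cancel only up to an error. We first show that $\rho$ kills this error.

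\subsection{The error terms}
Let $\CC$ and $\CC^2$ be the universal curve over $\M_g$ and its fiber square. Write $\pi$ for both projections, $K$ for the relative canonical class and $\delta$ for the diagonal. Let $J\subset H^{2g-2}(\M_g)$ be spanned by the classes
\[
\pi_*(K^2\beta),\qquad \pi_*\big((K_1K_2-(2g-2)K_1\delta)\,\beta\big),
\]
where $\beta$ is pure on $\CC$, respectively on $\CC^2$. The multiplier in the second expression is the Faber--Pandharipande cycle.

\begin{lemma}\label{J}
For $g\geq5$ we have $\rho(J)=0$.
\end{lemma}

\begin{proof}
Put $n=2g-4$, and let $y_1,\dots,y_n$ be the glued points. Extend $\beta$ to $\Mb_{g,1}$ or $\Mb_{g,2}$, and compute on the normalization of family (I). There
\[
K=2w+y_1+\dots+y_n
\]
is a sum of $2g-2$ sections, and $K$ restricts to zero on each $y_i$. Thus $K^2=2w\sum y_i$. So $\pi_*(K^2\beta)$ lies in the ideal of Lemma \ref{traces}, and is killed by $\rho$.

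For the second type, pull $\beta$ back to the space of genus two curves with rational tails and points $y_1,\dots,y_n,x_1,x_2$. Let $\tilde\beta$ be its pushforward to the $(n+2)$-fold fiber power of $C$. This contraction is an isomorphism wherever no three points coincide. On the diagonal $x_1=x_2$, the classes $\beta$ and $\tilde\beta$ therefore differ by classes supported on the sections $y_i$, and these are killed by $K$. Hence, over $\mathcal Y^\circ$, our class is
\begin{equation}\label{ss}
\sum_{s,s'}(s,s')^*\tilde\beta-(2g-2)\sum_s(s,s)^*\tilde\beta,
\end{equation}
where $s,s'$ run through the $2g-2$ sections.

For two points $p,r$, let $\beta[p,r]$ be the component of $\tilde\beta$ with $1$ in the slots $p,r$ and $V$ in the other $n$ slots, taken modulo traces. The odd part of $(s,s')^*\tilde\beta$ is $\beta[x_1,x_2]$ plus terms of the form $\beta[y,r]$, where $y$ is a glued point. The terms $\beta[x_1,x_2]$ cancel in \eqref{ss}. It remains to show that $\beta[y,r]=0$.

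Let $y'$ be the point glued to $y$, and let $p$ be any third point. The collisions $p=y$ and $p=y'$ give the same stable curve of genus $g$, in which $p$ lies on a rational bridge. So the restrictions of $\tilde\beta$ to these two diagonals agree wherever the remaining $n+1$ points are distinct. They are pure, so they differ by an element of the ideal in Lemma \ref{traces}. We compare their components with $1$ in the slot $r$ and $V$ in all the other slots.

If $r=y'$, we obtain $\beta[p,y']+\beta[y,y']=\beta[p,y']$. So $\beta[y,y']=0$.

If $r\neq y,y'$, the terms $\beta[p,r]$ cancel. We find that $\beta[y,r]$, with the slot $p$ renamed $y$, equals $\beta[y',r]$, with the slot $p$ renamed $y'$. But $\tilde\beta$ is invariant under the exchange of $y$ and $y'$. It follows that $\beta[y,r]$ is invariant under the exchange of the points $p$ and $y'$. This holds for every $p\neq y,y',r$. So $\beta[y,r]$ is invariant under all permutations of its $n$ points. As $V$ has odd degree, its coefficients lie in a quotient of $\Lambda^nV$, which is zero for $n>4$.
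\end{proof}

\subsection{The Serre derivative on moduli of curves}

\begin{proposition}\label{step}
Let $g\geq13$. If $\HH_{g+1,2}=0$, then $\HH_{g,2}\in J$.
\end{proposition}

\begin{proof}
Let $\mathcal U\subset\Mb_{g+1}$ be the open substack formed by $\M_{g+1}$ and the images of the gluing maps
\[
\iota_0:\CC^2\to\Mb_{g+1},\qquad \iota_1:\CC\times\Mb_{1,1}\to\Mb_{g+1}.
\]
The first is an \'etale double cover of a smooth divisor, with normal class $-K_1-K_2-2\delta$. The second embeds a smooth divisor, with normal class $-K-\lambda$, where $\lambda$ is the Hodge class of $\Mb_{1,1}$. Their fiber product is the diagonal of $\CC^2$. It maps to $\CC\times\Mb_{1,1}$ through a point of degree one.

Put $o=K/(2g-2)$. Define three maps $H^{2g}(\mathcal U)\to H^{2g-2}(\M_g)$ by
\[
t_1(x)=\pi_*(x|_{\CC\times\mathrm{pt}}),\qquad
t_2(x)=\pi_*\Big(o\int_{\Mb_{1,1}}\iota_1^*x\Big),\qquad
t_3(x)=\pi_*(o_2\,\iota_0^*x).
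\]
A pure class $x$ which vanishes on $\M_{g+1}$ can be written as $\iota_{0*}\beta_0+\iota_{1*}\beta_1$, with $\beta_0,\beta_1$ pure and $\beta_0$ symmetric. Put $b_0=\pi_*(o\,\beta_0|_\delta)$ and $b_1=\pi_*(o\,\beta_1|_{\CC\times\mathrm{pt}})$. Modulo $J$, we may discard multiples of $K^2$ and replace $o_1o_2$ by $o_1\delta$. The self-intersection formula then gives
\[
t_1(x)=-(2g-2)b_1,\qquad t_2(x)\equiv b_0-\frac{b_1}{24},\qquad t_3(x)\equiv b_1-4g\,b_0 .
\]
Therefore $t(x)\in J$, where
\[
t=t_2+\frac1{4g}\,t_3+\frac1{2g-2}\Big(\frac1{4g}-\frac1{24}\Big)t_1 .
\]

The Torelli map extends to $\mathcal U\to\A'_{g+1}$. On $\CC\times\Mb_{1,1}$ it factors through $\overline\A_1\times\A_g$. On $\CC^2$ it is the difference map to $\X_g$, followed by $\iota$. Take $x$ to be the pullback of $\overline{\NL}_{g+1,2}$. Its restriction to $\CC\times\mathrm{pt}$ comes from $\M_g$, so $t_1(x)=0$. Since $\HH_{g,0}=\HH_{g,1}=0$, formula \eqref{r1} gives $t_2(x)=-\frac1{24}\HH_{g,2}$.

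We compute $t_3(x)$ from \eqref{r2}. The difference map pulls $\theta$ back to $\frac12(K_1+K_2)+\delta$. So $[e]=\theta^g/g!$ contributes a tautological class of codimension $g-1$, which is zero by \cite{Lo}. The cycle $Z^1_{g,2}$ pulls back to the locus where $x_1,x_2$ have the same image under the double cover. It has degree two over the point $x_2$, so $t_3(x)=2\HH_{g,2}$. Altogether
\[
t(x)=\frac{12-g}{24g}\,\HH_{g,2}.
\]
If $\HH_{g+1,2}=0$, this class lies in $J$.
\end{proof}

The factor $12-g$ reflects the identity $\vartheta(\Delta^2)=0$, and accounts for the exceptional genus $13$.

\begin{corollary}\label{biell}
$\HH_{g,2}\neq0$ for $g=12$ and for all $g\geq14$.
\end{corollary}

\begin{proof}
For even $g$ this is Proposition \ref{even}. For even $g\geq14$, that proposition and Lemma \ref{J} show moreover that $\HH_{g,2}\notin J$. Hence $\HH_{g+1,2}\neq0$ by Proposition \ref{step}.
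\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
The ``if'' part follows from Theorem \ref{ggi} and the vanishing of $\HH_{g,0}$ and $\HH_{g,1}$. For the converse we may assume that $\Mod_{2g-24}\neq0$, so that $g=12$ or $g\geq14$. Suppose that $\sum c_d\HH_{g,d}=0$, and put $\varphi=\sum c_da_d$. Then $\varphi$ vanishes on $\Delta^3\Mod_{2g-36}$; this is Proposition \ref{cube}, and is vacuous for $g=12$.

That subspace is the kernel of $a_2$ on $\Delta^2\Mod_{2g-24}$. So $\varphi-c\,a_2$ vanishes on $\Delta^2\Mod_{2g-24}$ for some constant $c$. By the ``if'' part, $c\,\HH_{g,2}=0$. Corollary \ref{biell} gives $c=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The functionals $a_2,\dots,a_{r+1}$ are a basis of the dual of $\Delta^2\Mod_{2g-24}$. Together with \cite{Lo}, this gives (1) and (2). For (3), note that $a_d$ vanishes on this space exactly when it is proportional to $a_1$ on all cusp forms. This happens exactly when all the eigenvalues of $T_d$ coincide.
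\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}]
We must show that $U_g=\Mod_{2g}$. It is proved in \cite{GGI} that this holds for $g\leq7$, and that every $U_g$ is stable under the Hecke operators.

Let $E_k$ denote the Eisenstein series with constant term $1$. By Proposition \ref{serre}, $U_8$ contains
\[
-\tfrac67\,\vartheta E_{14}=1-\tfrac{192}7\,q+\cdots.
\]
This is neither a cusp form nor $E_{16}=1+\frac{16320}{3617}q+\cdots$. Since $\dim\Mod_{16}=2$, Hecke stability gives $U_8=\Mod_{16}$.

Now let $g\geq8$, and assume that $U_g=\Mod_{2g}$. This space contains forms with leading terms $1$ and $q$. The operator $\vartheta$ multiplies these leading terms by $-g/6$ and $1-g/6$, which are non-zero. By Proposition \ref{serre}, the map $(a_0,a_1):U_{g+1}\to\C^2$ is surjective. Its kernel on $\Mod_{2g+2}$ is $\Delta^2\Mod_{2g-22}$, and this lies in $U_{g+1}$ by Theorem \ref{main}. Hence $U_{g+1}=\Mod_{2g+2}$.
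\end{proof}

\end{document}
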